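# Nonlinear Landau damping by the contraction principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of the Mouhot–Villani theorem on nonlinear Landau damping. We exhibit one weighted supremum norm in Fourier variables in which the Duhamel term of the Vlasov equation is a bounded bilinear map, globally in time and with no loss of regularity. Global existence and damping then follow from Banach's fixed point theorem. Plasma echoes are handled by one elementary inequality. The argument only requires the Fourier coefficients of the potential to be bounded, so it also covers interactions more singular than Coulomb's, up to the Dirac potential.

## 1. The theorem

Let $d\ge1$ and $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. We study the Vlasov equation
$$
\partial_t f+v\cdot\nabla_x f+F[f]\cdot\nabla_v f=0,\qquad F[f]=-\nabla W*\rho,\qquad \rho=\int f\,dv, \tag{1}
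$$
on $\mathbb T^d\times\mathbb R^d$. A *classical solution* is a $C^1$ function $f$ such that $f(t)\in L^1$, the force $F[f]$ is continuous in $(t,x)$, and (1) holds pointwise. As in [1], we write
$$
\hat\rho(k)=\int\rho\,e^{-2\pi i k\cdot x}dx,\qquad
\tilde f(k,\eta)=\iint f\,e^{-2\pi i(k\cdot x+\eta\cdot v)}dx\,dv .
$$

We make three assumptions on the equilibrium $f^0(v)$ and the potential $W$, with positive constants $\lambda,C_0,C_W,\kappa$.

**(H1)** $0\le f^0\in L^1(\mathbb R^d)$ and $|\tilde f^0(\eta)|\le C_0e^{-2\pi\lambda|\eta|}$.

**(H2)** $W$ is a real distribution and $|\hat W(k)|\le C_W$ for $k\neq0$.

**(L)** $|1-\mathcal L(k,\xi)|\ge\kappa$ for all $k\ne0$ and $\operatorname{Re}\xi<\lambda$, where
$$
\mathcal L(k,\xi)=\int_0^\infty e^{2\pi|k|\xi t}K_k(t)\,dt,\qquad K_k(t)=-4\pi^2\hat W(k)\,|k|^2\,t\,\tilde f^0(kt).
$$

**Theorem.** *Assume (H1), (H2) and (L). Let $0<\lambda'<\lambda$, $0<\mu'<\mu$ and $r\in\mathbb N$. There are $\varepsilon,C>0$, depending only on $d,\lambda,\lambda',\mu,\mu',C_0,C_W,\kappa,r$, with the following property. If $0\le f_i\in L^1(\mathbb T^d\times\mathbb R^d)$ and*
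$$
\delta:=\sup_{k,\eta}\ \big|\widetilde{(f_i-f^0)}(k,\eta)\big|\,e^{2\pi\lambda|\eta|+2\pi\mu|k|}\le\varepsilon,
$$
*then (1) has a classical solution $f\geq0$ for $t\ge0$ with $f(0)=f_i$, and the following hold.*

*(a) For $k\neq0$, $|\hat\rho(t,k)|\le C\delta e^{-2\pi(\lambda't+\mu')|k|}$. With $\rho_\infty=\iint f_i$,*
$$\|\rho(t)-\rho_\infty\|_{C^r(\mathbb T^d)}\le C\delta e^{-2\pi\lambda't}.$$

*(b) There are analytic functions $P_\infty(x,v)$ and $f_{+\infty}(v)=\int P_\infty\,dx$ such that*
$$
\|f(t,x+tv,v)-P_\infty\|_{C^r(\mathbb T^d\times\mathbb R^d)}+\Big\|\int f(t,x,\cdot)\,dx-f_{+\infty}\Big\|_{C^r(\mathbb R^d)}\le C\delta e^{-2\pi\lambda't}.
$$

*(c) $f(t)\to f_{+\infty}$ weakly, against bounded continuous functions. For every $(k,\eta)$,*
$$
|\tilde f(t,k,\eta)-\mathbf 1_{k=0}\tilde f_{+\infty}(\eta)|\le C\delta\, e^{2\pi\lambda'|\eta|}\,e^{-2\pi\lambda't}.
$$

*(d) If $W$ is even, the solution extends to all $t\in\mathbb R$. For $t\le0$, (a)–(c) hold with $|t|$ in the bounds and with a limit profile $f_{-\infty}$.*

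*(e) Suppose also that $\hat W(k)=O(|k|^{-2})$, that all derivatives of $f^0$ are integrable, and that $\iint|f_i-f^0|e^{2\pi\beta|v|}<\infty$ for some $\beta>0$. Then $f$ is the only classical solution with datum $f_i$.*

This contains the theorem of Mouhot and Villani [1, Théorème 1], with the same rates and the same uniformity of the constants. They assume $|\hat W(k)|\le C_W|k|^{-1-\gamma}$ with $\gamma\ge1$, and $\sum_n\lambda^n\|\nabla^nf^0\|_{L^1}/n!\le C_0$. They also add $\iint|f_i-f^0|e^{2\pi\beta|v|}$ to $\delta$. These assumptions imply (H2) and the hypotheses of (e).

Condition (L) is their linear stability condition in its standard form, as in [3, Definition 1.1]. The text of [1] has a misprint in this condition. It also leaves implicit the absence of growing modes and, for negative times, the evenness of $W$. The appendix shows that neither requirement can be dropped. The appendix is not used in the proof.

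## 2. Earlier proofs and what is new

The original proof [2] uses a Newton scheme, analytic estimates on characteristics and a detailed study of echoes. Bedrossian, Masmoudi and Mouhot [3] replaced the Newton scheme by paraproducts and energy estimates, and treated Gevrey data of exponent $s>1/(2+\gamma)$. Grenier, Nguyen and Rodnianski [4] gave a much shorter proof using generator functions and pointwise resolvent bounds; see also [7] for the analytic case. Ionescu, Pausader, Wang and Widmayer [8] reached the endpoint $s=1/3$ for Vlasov–Poisson.

The benchmark for simplicity is [4], as streamlined in Bedrossian's notes [5]. In September 2026 Bedrossian described this as the simplest known proof, and presented a Lean formalization for small backgrounds [6].

The proofs in [3, 4, 5, 8] have a common structure:

- an energy estimate for the distribution function, with commutator estimates and velocity moments;
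- a separate nonlinear estimate for the density;
- a bootstrap coupling the two;
- a local existence theory justifying the computations (see [6] for the work this takes).

**What is new.**

1. These four components are replaced by one bilinear estimate, Proposition 2, and the contraction principle. The estimate uses no cancellation. It reduces to a pointwise inequality, Lemma 1, and two elementary integrals.
2. Existence and damping need no velocity moments, and they hold for bounded $\hat W$. This means $\gamma\ge-1$ in place of $\gamma\ge1$. For example, (L) holds for the Dirac potential $\hat W\equiv1$ with $\tilde f^0=e^{-2\pi|\eta|}$ and any $\lambda<1$. To my knowledge this extension is new.

Like the theorem of [1], our result concerns analytic data. We do not reprove the Gevrey results of [3, 4, 8].

**Borrowed ideas.** Measuring regularity along free transport comes from [2]. The slowly shrinking radius with a polynomial correction comes from [3, 4], as does giving the density an extra power of time. Lemma 1 is a reduced form of the resonant/non-resonant splittings in [2, 3, 4], and the use of a resolvent kernel follows [4].

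Benedetto, Caglioti and Rossi [9] used Fourier supremum norms and Cauchy–Kovalevskaya estimates for the HMF model, where $\hat W$ has only the modes $\pm1$. Contraction in such norms is familiar for Navier–Stokes [10]. The uniqueness argument uses the $H^{-1}$ norm, as Loeper does [11].

Only textbook results are quoted in the proof. The notation $\lesssim$ hides constants depending only on the parameters listed in the theorem.

## 3. The integral equation and the norm

Write $z=(k,\eta)\in\mathbb Z^d\times\mathbb R^d$ and $\langle z\rangle=1+|k|+|\eta|$. In terms of the profile $P(t,x,v)=f(t,x+tv,v)$, equation (1) reads
$$
\partial_tP+F(t,x+tv)\cdot(\nabla_v-t\nabla_x)P=0,\qquad \hat F(t,l)=-2\pi i\,l\,\hat W(l)\,\tilde P(t,l,lt). \tag{2}
$$
Put $\tilde P=g^0+g$, where $g^0(z)=\mathbf 1_{k=0}\tilde f^0(\eta)$, and let $g_i=\widetilde{(f_i-f^0)}$. For any function $g(t,z)$, define its *density* by
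$$\varrho_g(t,k)=g(t,k,kt),\qquad k\ne0.$$
Taking the Fourier transform of (2) and integrating in time gives
$$
g=g_i+B(\varrho_g,g^0)+B(\varrho_g,g), \tag{3}
$$
where
$$
B(\varrho,h)(t,z)=-4\pi^2\sum_{l\ne0}\hat W(l)\int_0^t l\cdot(\eta-ks)\,\varrho(s,l)\,h(s,k-l,\eta-ls)\,ds .
$$
We solve (3) first and return to (1) in Section 6.

Let $\nu=\min(\lambda-\lambda',\mu-\mu')$, so that $2\pi\lambda'+5\nu\le2\pi\lambda$ and $2\pi\mu'+5\nu\le 2\pi\mu$. Define
$$
\theta(t)=\nu+\frac{\nu}{\sqrt{1+t}},\qquad
A_t(z)=\langle z\rangle^{d+3}\exp\big(2\pi\mu'|k|+2\pi\lambda'|\eta|+\theta(t)\langle z\rangle\big),
$$
$$
\omega_t(z)=\begin{cases}1+t&\text{if }k\ne0\text{ and }\eta=kt,\\ 1&\text{otherwise.}\end{cases}
$$
Let $\mathcal X$ be the Banach space of continuous functions $g(t,z)$, $t\geq0$, with finite norm
$$
\|g\|=\sup_{t,z}\ \omega_t(z)A_t(z)\,|g(t,z)| .
$$
For a continuous function $\varrho(t,k)$, $k\neq0$, put
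$$
[\varrho]=\sup_{t\ge0,\ k\ne0}\ w_k(t)\,|\varrho(t,k)|,\qquad w_k(t)=(1+t)A_t(k,kt).
$$
Thus $[\varrho_g]\le\|g\|$. Since $\omega_t(z)\le\langle z\rangle$ and $\theta\le2\nu$, the hypotheses give
$$
\|g^0\|\lesssim1,\qquad \|g_i\|\lesssim\delta. \tag{4}
$$

## 4. The bilinear estimate

For $0\le s\le t$ and a given $z$, set
$$D=(\theta(s)-\theta(t))\langle z\rangle\ge0,\qquad\text{so that}\qquad A_t(z)=e^{-D}A_s(z).$$
The exponent in $A_s$ is subadditive in $z$, and $\langle p+q\rangle^{d+3}\lesssim\langle p\rangle^{d+3}+\langle q\rangle^{d+3}$. Hence
$$
\frac{A_t(z)}{A_s(p)A_s(q)}\lesssim e^{-D}\big(\langle p\rangle^{-d-3}+\langle q\rangle^{-d-3}\big)\qquad\text{whenever } z=p+q. \tag{5}
$$
Also, $\eta-ks=(\eta-ls)-(k-l)s$ gives
$$
|\eta-ks|\le(1+s)\,\langle k-l,\eta-ls\rangle\qquad\text{for every }l\in\mathbb Z^d. \tag{6}
$$

The factor $1+s$ in (6) will be paid for by the extra weight on the density. We must therefore recover that extra weight when estimating the density of $B$. The following lemma does this, and it is our entire analysis of echoes.

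**Lemma 1.** *For all $0\le s\le t$, $z=(k,\eta)$ and $l\in\mathbb Z^d$, including $l=0$,*
$$
\omega_t(z)\,\frac{|\eta-ks|}{1+s}\lesssim e^{D/2}\,\langle k-l,\eta-ls\rangle .
$$

*Proof.* If $\omega_t(z)=1$, use (6). Otherwise $k\ne0$ and $\eta=kt$, so $|\eta-ks|=|k|(t-s)$.

Suppose $|k|(t-s)\le s/2$. Then $ks$ is a nearest point to $\eta$ in the lattice $s\mathbb Z^d$, so $|\eta-ks|\le|\eta-ls|$. Moreover $1+t\le\frac32(1+s)$. The claim follows.

Suppose $|k|(t-s)>s/2$. Then $t=s+(t-s)\le3|k|(t-s)$, and
$$
D\ge|\theta'(t)|\,(t-s)\,|k|(1+t)=\frac{\nu|k|(t-s)}{2\sqrt{1+t}}\ge\frac{\nu t}{6\sqrt{1+t}} .
$$
Hence $1+t\lesssim e^{D/2}$, and (6) finishes the proof. ∎

**Proposition 2.** *If $[\varrho]<\infty$ and $h\in\mathcal X$, then $B(\varrho,h)\in\mathcal X$ and*
$$\|B(\varrho,h)\|\lesssim[\varrho]\,\|h\|.$$

*Proof.* Fix $(t,z)$, and write $p=(l,ls)$ and $q=z-p=(k-l,\eta-ls)$. By (H2), the definition of the norms and (5),
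$$
\omega_t(z)A_t(z)|B(\varrho,h)(t,z)|\lesssim[\varrho]\,\|h\|\sum_{l\ne0}\int_0^t|l|\;\omega_t(z)\frac{|\eta-ks|}{1+s}\;e^{-D}\big(\langle p\rangle^{-d-3}+\langle q\rangle^{-d-3}\big)\,ds .
$$
Apply Lemma 1 with $0$ in place of $l$ to the term containing $p$, and with $l$ itself to the term containing $q$. The sum is then $\lesssim I_1+I_2$, where
$$
I_1=\int_0^t\langle z\rangle e^{-D/2}\sum_{l\ne0}\frac{|l|}{\langle p\rangle^{d+3}}\,ds,\qquad
I_2=\sum_{l\ne0}\int_0^t\frac{|l|\,ds}{\langle q\rangle^{d+2}} .
$$
Since $\langle p\rangle\ge|l|(1+s)$, the sum inside $I_1$ is $\lesssim(1+s)^{-d-3}\lesssim|\theta'(s)|$. Therefore
$$
I_1\lesssim\int_0^t|\theta'(s)|\langle z\rangle e^{-D/2}\,ds=2\int_0^t\partial_s\big(e^{-D/2}\big)\,ds\le2 .
$$
In $I_2$, substitute $y=|l|s-\eta\cdot l/|l|$. Then $|y|\le|\eta-ls|$, so
$$
I_2\le\sum_{l}\int_{\mathbb R}\frac{dy}{(1+|k-l|+|y|)^{d+2}}\lesssim\sum_l\frac1{(1+|k-l|)^{d+1}}\lesssim1 .
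$$
Finally, by (6) the $l$-th integrand in the definition of $B$ is $O(|l|^{-d-2})$, uniformly in $(s,z)$. So the series converges locally uniformly and $B(\varrho,h)$ is continuous. ∎

## 5. The linear term

We use the Paley–Wiener theorem [12, Theorem 19.2]: up to a constant factor, the Laplace transform is an isometry from $L^2(0,\infty)$ onto the space of holomorphic functions $\Phi$ on $\operatorname{Re}\zeta>0$ with finite norm $\sup_{\sigma>0}\|\Phi(\sigma+i\,\cdot)\|_{L^2(\mathbb R)}$.

**Lemma 3.** *For each $u\in\mathcal X$, the equation $g=u+B(\varrho_g,g^0)$ has a unique solution $g=Su\in\mathcal X$. The map $S$ is linear and $\|Su\|\lesssim\|u\|$.*

*Proof.* By definition, $B(\varrho,g^0)(t,k,kt)=\int_0^tK_k(t-s)\varrho(s,k)\,ds$. Hence $g$ is a solution exactly when $g=u+B(\varrho,g^0)$ for some $\varrho$ satisfying
$$
\varrho(t,k)=\varrho_u(t,k)+\int_0^tK_k(t-s)\,\varrho(s,k)\,ds\qquad(k\ne0). \tag{7}
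$$
By Gronwall's lemma, (7) has at most one continuous solution. By Proposition 2 and (4), it suffices to find one with $[\varrho]\lesssim\|u\|$.

Fix $k\neq0$. Let $a=2\pi\lambda'+4\nu\le2\pi\lambda-\nu$ and $N(t)=e^{a|k|t}K_k(t)$. Then $|N(t)|\lesssim|k|^2te^{-\nu|k|t}$, so $N\in L^1$ and $\|N\|_{L^2}\lesssim|k|^{1/2}$. The Laplace transform of $N$ is
$$\mathcal N(\zeta)=\mathcal L\Big(k,\frac{a|k|-\zeta}{2\pi|k|}\Big),$$
so (L) gives $|1-\mathcal N|\ge\kappa$ on $\operatorname{Re}\zeta>0$. By Paley–Wiener, $\mathcal N/(1-\mathcal N)$ is the Laplace transform of a function $R$ with
$$\|R\|_{L^2}\le\kappa^{-1}\|N\|_{L^2}\lesssim|k|^{1/2}.$$
Comparing Laplace transforms gives $R=N+N*R$. It follows that (7) is solved by
$$
\varrho(t,k)=\varrho_u(t,k)+\int_0^te^{-a|k|(t-s)}R(t-s)\,\varrho_u(s,k)\,ds .
$$
Since $\theta$ is decreasing and $\theta\le2\nu$, for $s\le t$ we have
$$
\frac{w_k(t)}{w_k(s)}\le\big(1+|k|(t-s)\big)^{d+4}e^{(2\pi\lambda'+2\nu)|k|(t-s)}\lesssim e^{(a-\nu)|k|(t-s)} .
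$$
Therefore, using Cauchy–Schwarz in the last step,
$$
w_k(t)|\varrho(t,k)|\lesssim\|u\|\Big(1+\int_0^\infty e^{-\nu|k|s}|R(s)|\,ds\Big)\lesssim\|u\|.\qquad∎
$$

## 6. Proof of (a)–(d)

**The fixed point.** By Lemma 3, equation (3) is equivalent to
$$
g=Sg_i+SB(\varrho_g,g).
$$
By (4), Proposition 2 and Lemma 3, there is a constant $M\ge1$ such that
$$\|Sg_i\|\le M\delta,\qquad \|SB(\varrho_g,h)\|\le M\|g\|\,\|h\|.$$
Take $\varepsilon=1/(8M^2)$. For $\delta\le\varepsilon$, the map $g\mapsto Sg_i+SB(\varrho_g,g)$ sends the ball $\|g\|\le2M\delta$ into itself, with Lipschitz constant at most $4M^2\delta\le\frac12$. So (3) has a unique solution with
$$
\|g\|\le2M\delta. \tag{8}
$$
It remains to read off the conclusions.

**Convergence of the profile.** With $p=(l,lt)$, $l\neq0$, and $q=z-p$, we have
$$A_t(p)A_t(q)\ge|l|^{d+3}\langle q\rangle\, e^{2\pi\lambda't+\nu\langle z\rangle}.$$
Differentiating (3) and using (4), (6) and (8), we get
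$$
|\partial_tg(t,z)|\lesssim\delta\sum_{l\ne0}\frac{|l|\langle q\rangle}{A_t(p)A_t(q)}\lesssim\delta\,e^{-2\pi\lambda't-\nu\langle z\rangle}. \tag{9}
$$
The differentiated series converges uniformly, so $\partial_tg$ is continuous. By (9), $g(t)$ has a continuous limit $g_\infty$, and
$$
|g(t,z)-g_\infty(z)|\lesssim\delta\,e^{-2\pi\lambda't-\nu\langle z\rangle}. \tag{10}
$$

**Return to the Vlasov equation.** Since $W$, $f^0$ and $f_i$ are real, $\overline{g(t,-z)}$ also satisfies (3) and (8). It therefore equals $g$. So the inverse Fourier transform $P$ of $g^0+g$ is real. By (8) and (9), $P$ is smooth in $(x,v)$ and $C^1$ in all variables.

Define $F$ by the second formula in (2). It is real, continuous, and smooth in $x$ with bounded derivatives. By (3), $P$ satisfies (2). Thus $f(t,x,v)=P(t,x-tv,v)$ solves
$$\partial_tf+v\cdot\nabla_xf+F\cdot\nabla_vf=0,\qquad f(0)=f_i.$$
Hence $f(t)$ is $f_i$ composed with a measure-preserving flow, and $0\le f(t)\in L^1$. Its Fourier transform is then continuous, so
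$$
\tilde f(t,k,\eta)=(g^0+g)(t,k,\eta+kt) \tag{11}
$$
holds at every point. Setting $\eta=0$ gives $\hat\rho(t,k)=\varrho_g(t,k)$ for $k\ne0$. Thus $F=F[f]$, and $f$ is a classical solution of (1).

**(a)** The bound on $\hat\rho(t,k)$ follows from (8). Conservation of mass gives $\hat\rho(t,0)=\rho_\infty$. Summing over $k\neq0$ gives the $C^r$ bound.

**(b)** Let $P_\infty$ be the inverse Fourier transform of $g^0+g_\infty$. The latter decays exponentially, so $P_\infty$ and $f_{+\infty}$ are analytic. Multiply (10) by $\langle z\rangle^r$, integrate in $\eta$ and sum in $k$. This bounds the first term in (b), and averaging in $x$ bounds the second.

**(c)** By Fatou's lemma, $0\le f_{+\infty}\in L^1$. Its Fourier transform is $\tilde f^0+g_\infty(0,\cdot)$. For $k=0$, the estimate follows from (10) and (11). For $k\ne0$, it follows from (8), (11) and $|\eta+kt|\ge t-|\eta|$. Lévy's continuity theorem then gives weak convergence.

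**(d)** The map $f\mapsto f(-t,x,-v)$ preserves (1) and $\delta$, and replaces $f^0(v)$ by $f^0(-v)$. For even $W$, this replaces $K_k$ by $K_{-k}$, so (L) is preserved. Apply the result for $t\geq 0$ to the reflected data. The two solutions join in a $C^1$ way at $t=0$, because (1) determines $\partial_tf(0)$. ∎

## 7. Proof of (e)

The fixed point is already unique in the ball (8). We now prove uniqueness among all classical solutions. By time reversal it suffices to consider positive times. Let $f^*$ be a classical solution on $[0,T]$ with datum $f_i$, density $\rho^*$ and force $F^*$. In this section constants may depend on $T$ and on both solutions.

**An integrable majorant.** Put $b=T(\|F\|_\infty+\|F^*\|_\infty)$ and
$$m(v)=\sup\{f_i(y,w):\ y\in\mathbb T^d,\ |w-v|\le b\}.$$
We claim $m\in L^1$. Sobolev's inequality gives
$$\sup_{|w-v|\le b}f^0(w)\le C\sum_{|n|\le d+1}\int_{|w-v|\le b+1}|\partial^nf^0|\,dw,$$
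which is integrable in $v$. The function $h=f_i-f^0$ is bounded and Lipschitz, so
$$|h(x,v)|^{2d+1}\le C\iint_{|w-v|\le1}|h(y,w)|\,dy\,dw\le Ce^{-2\pi\beta|v|}.$$
This proves the claim.

Let $\Phi_{s\to t}=(X_{s\to t},V_{s\to t})$ be the measure-preserving flow of our smooth force $F$. By Peano's theorem, a characteristic of $F^*$ passes through every point, and $f^*$ is constant along it. Bounding the change of velocity along both kinds of characteristics gives
$$
0\le f^*\big(s,\Phi_{t\to s}(x,v)\big)\le m(v)\qquad(0\le s,t\le T). \tag{12}
$$
In particular, $0\le f^*\le m$.

**Comparison of the forces.** Fix $t$ and $\varphi\in C^\infty(\mathbb T^d)$, and let $\psi(s,\cdot)=\varphi\circ X_{s\to t}$. Then
$$(\partial_s+v\cdot\nabla_x+F\cdot\nabla_v)\psi=0,\qquad |\nabla_v\psi|\le C\,|\nabla\varphi|\circ X_{s\to t}.$$
Test the equations for $f^*$ and $f$ against $\psi$. The majorant $m$ allows us to remove a cutoff in $v$, and we obtain
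$$
\int(\rho^*-\rho)(t)\,\varphi\,dx=\int_0^t\!\!\iint f^*\,(F^*-F)\cdot\nabla_v\psi\,dx\,dv\,ds .
$$
By (12), and a change of variables in the second integral,
$$
\iint f^*|F^*-F|^2\le\|m\|_{L^1}\|F^*-F\|_{L^2}^2,\qquad
\iint f^*|\nabla_v\psi|^2\le C\|m\|_{L^1}\|\nabla\varphi\|_{L^2}^2 .
$$
Using $\hat W(k)=O(|k|^{-2})$, and then duality and Cauchy–Schwarz, we find
$$
\|(F^*-F)(t)\|_{L^2}\le C\|(\rho^*-\rho)(t)\|_{\dot H^{-1}}\le C\int_0^t\|(F^*-F)(s)\|_{L^2}\,ds .
$$
Gronwall's lemma gives $F^*=F$, and hence $f^*=f$. The theorem is proved. ∎

## Appendix. The hypotheses as printed in [1]

**A misprint.** The definition of $\mathcal L$ in [1] has $|\tilde f^0(kt)|$ in place of $\tilde f^0(kt)$. Section 3 of [1] makes clear that the Laplace transform of $K_k$ is meant, as in [3]. The use of $\bar\xi$ in place of $\xi$ there changes nothing.

**Growing modes.** In [1], the bound $|1-\mathcal L|\ge\kappa$ is written only for $0\le\operatorname{Re}\xi<\lambda$. Condition (L) is equivalent, with the same $\kappa$, to that bound together with
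$$
\mathcal L(k,\xi)\ne1\qquad\text{for }\operatorname{Re}\xi<0. \tag{13}
$$
Indeed, $1/(1-\mathcal L)$ is then holomorphic on $\operatorname{Re}\xi\le0$ and tends to $1$ at infinity there, so the maximum principle applies.

Assuming (13) loses no generality, because it *follows from the conclusion* of [1]. To see this, suppose the conclusion holds and $f^0\not\equiv0$. Fix $k\neq0$ and take
$$f_i=f^0(v)\big(1+\epsilon e^{-|v|^2}\cos(2\pi k\cdot x)\big),\qquad \epsilon\to0.$$
This perturbation has size $O(\epsilon)$ in the norm of [1]. So $|\hat\rho(t,l)|\le C\epsilon|l|^{-d-2}$ for $l\neq 0$ and all $t\ge0$.

Since $|g^0+g|\le\|f_i\|_{L^1}$, equation (3) shows that $g\to0$ pointwise and boundedly. By dominated convergence, $\epsilon^{-1}B(\varrho_g,g)(t,k,kt)\to0$, boundedly on bounded time intervals. By Gronwall's lemma, $2\hat\rho(t,k)/\epsilon$ converges to the solution of
$$
u(t)=\int f^0(v)e^{-|v|^2}e^{-2\pi itk\cdot v}dv+(K_k*u)(t),
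$$
which is therefore bounded. For $\operatorname{Re}\xi<0$ and $\zeta=-2\pi|k|\xi$, taking Laplace transforms gives
$$
\big(1-\mathcal L(k,\xi)\big)\int_0^\infty e^{-\zeta t}u(t)\,dt=\int\frac{f^0(v)e^{-|v|^2}}{\zeta+2\pi ik\cdot v}\,dv .
$$
The right side has positive real part, which proves (13).

The bound on the strip alone does not imply (13). Take $d=1$, $f^0=1/(\pi(1+v^2))$, $W=-8\cos2\pi x$ and $\lambda=\frac12$. Then $\tilde f^0>0$ and
$$1-\mathcal L(\pm1,\xi)=\frac{(\xi+1)(\xi-3)}{(\xi-1)^2}.$$
This has modulus at least $1$ on the strip, but it vanishes at $\xi=-1$. So (13) must be read as part of the hypothesis of [1].

**Evenness.** Pair potentials are even, and we used this only to reverse time. For general $W$, our proof gives (d) whenever $f^0(-v)$ also satisfies (L).

Some such assumption is needed. Take $d=1$, $\hat W$ supported on $\{\pm1\}$, and an admissible $f^0$ with $\max(f^0)'\ne-\min(f^0)'$. For $\operatorname{Re}\xi<0$,
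$$\mathcal L(1,\xi)=\hat W(1)Z(\xi),\qquad Z(\xi)=\int\frac{(f^0)'(v)}{v+i\xi}\,dv,$$
and $\pi^{-1}\operatorname{Im}Z$ is the Poisson integral of $(f^0)'$. Hence, for some $\xi_0$ in this half-plane, $\overline{Z(\xi_0)}$ lies outside the closure of the range of $Z$.

Choose $\hat W(1)=1/\overline{Z(\xi_0)}$. Then (L) holds for small $\lambda$. For the reflected profile, however, $\mathcal L(1,\xi)=\hat W(1)\overline{Z(\bar\xi)}$ equals $1$ at $\xi=\bar\xi_0$. This violates (13), so the conclusion fails for negative times.

## References

1. C. Mouhot, C. Villani, *Amortissement Landau*, arXiv:0905.2168; English version, *Landau damping*, arXiv:0905.2167.
2. C. Mouhot, C. Villani, *On Landau damping*, Acta Math. 207 (2011), 29–201.
3. J. Bedrossian, N. Masmoudi, C. Mouhot, *Landau damping: paraproducts and Gevrey regularity*, Ann. PDE 2 (2016), article 4; arXiv:1311.2870.
4. E. Grenier, T. T. Nguyen, I. Rodnianski, *Landau damping for analytic and Gevrey data*, Math. Res. Lett. 28 (2021); arXiv:2004.05979.
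5. J. Bedrossian, *A brief introduction to the mathematics of Landau damping*, arXiv:2211.13707.
6. J. Bedrossian, *Formalization of Landau damping in the Vlasov–Poisson equations in Lean*, arXiv:2609.16801.
7. T. T. Nguyen, *Remarks on Landau damping*, arXiv:2505.10058.
8. A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, *Nonlinear Landau damping and wave operators in sharp Gevrey spaces*, arXiv:2405.04473.
9. D. Benedetto, E. Caglioti, S. Rossi, *Comparison between the Cauchy problem and the scattering problem for the Landau damping in the Vlasov-HMF equation*, arXiv:2103.15932.
10. Y. Le Jan, A.-S. Sznitman, *Stochastic cascades and 3-dimensional Navier–Stokes equations*, Probab. Theory Related Fields 109 (1997), 343–366.
11. G. Loeper, *Uniqueness of the solution to the Vlasov–Poisson system with bounded density*, J. Math. Pures Appl. 86 (2006), 68–79.
12. W. Rudin, *Real and Complex Analysis*, 3rd ed., McGraw-Hill, 1987.
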